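\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\OO{{\mathcal O}}
\def\AA{{\mathbb A}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbf R}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cY{{\mathcal Y}}
\def\mm{{\mathfrak m}}
\def\pp{{\mathfrak p}}
\def\qq{{\mathfrak q}}
\def\rhobar{{\overline{\rho}}}
\def\rbar{{\overline{r}}}
\def\pibar{{\overline{\pi}}}
\def\Qlbar{{\overline{\QQ}_{\ell}}}
\def\unif{\varpi}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
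\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{On Ihara's lemma for division algebras over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70 (Primary), 11F33, 11G09, 22E50 (Secondary)}

\maketitle

We prove Ihara's lemma, in the form proposed by Clozel, Harris and Taylor, for mod $\ell$ automorphic forms on a class of division algebras of arbitrary degree over a global function field, and for the cohomology of the associated moduli spaces of $\mathcal D$-elliptic sheaves. We also determine the local components of these spaces at the split places.

\section{Introduction}

In~\cite{CHT}, Clozel, Harris and Taylor conjecture the following generalization of Ihara's lemma. Take the mod $\ell$ automorphic forms on an anisotropic form of $\GL_n$ that belong to an irreducible Galois representation. Then, at a split place $v$, every irreducible subrepresentation of this space should be generic. For unitary groups over number fields the conjecture has been studied by Boyer~\cite{Bo2,Bo3} through the cohomology of Shimura varieties, and Yang~\cite{Ya} proves it for banal $\ell$ under genericity and other hypotheses. Sorensen~\cite{So} relates it to local-global compatibility of the kind proved by Emerton~\cite{Em} for modular curves.

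Over a function field the basic anisotropic forms of $\GL_n$ are the unit groups of division algebras. For $\GL_n$ itself the statement follows from the Fourier expansion of cusp forms, and for quaternion algebras it follows from strong approximation. Neither argument applies to a division algebra of degree at least three, and we know of no earlier result in that case. This paper treats division algebras of every degree, subject to a condition on their local invariants.

Let $F$ be a global function field of characteristic $p$, with adeles $\AA$ and absolute Galois group $\Gamma_F$. Fix $n \geq 2$ and a prime $\ell$ not dividing $2pn$. Let $\OO$ be the ring of integers of a finite extension of $\QQ_{\ell}$ containing $\sqrt p$ and the $p$th roots of unity, with uniformizer $\unif$ and residue field $k$. Let
$$\rhobar: \Gamma_F \rightarrow \GL_n(k)$$
be a continuous representation whose restriction to the Galois group of $F\overline{\mathbb F}_p$ is absolutely irreducible. We write $\rhobar_x$ for its restriction to a decomposition group at $x$.

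Call a central simple $F$-algebra $D$ of degree $n$ {\em balanced} if, for some $r \geq 0$, its local invariant is $1/n$ at $r$ places, $-1/n$ at $r$ other places, and zero elsewhere. It is a division algebra when $r \geq 1$. Every quaternion algebra is balanced, and so is the endomorphism algebra of every supersingular Drinfeld module of rank $n$.

Let $S$ be the set of places where $D$ ramifies. Let $\Sigma$ be a nonempty finite set of places containing $S$ and the places where $\rhobar$ ramifies. Put $K^{\Sigma} = \prod_{w \notin \Sigma} \GL_n(\OO_{F_w})$, and let $\TT$ be the spherical Hecke algebra over $\OO$ at the places outside $\Sigma$. The normalized Satake isomorphism attaches maximal ideals $\mm$ and $\mm^{\vee}$ of $\TT$ to $\rhobar$ and to its dual. Let $\cA_D$ be the space of smooth $k$-valued functions on $D^{\times} \backslash D_{\AA}^{\times}/K^{\Sigma}$.

To a local Galois representation $\rbar$ over $k$ we attach in section 2 a representation $\pibar(\rbar)$ of $\GL_n$, following Emerton and Helm~\cite{EH}. By construction it is a space of Whittaker functions, so its irreducible subrepresentations are generic.

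\begin{thm} \label{thm:main}
Let $D$ be a balanced division algebra. There is an admissible representation $\pi_S$ of $\prod_{x \in S} D_x^{\times}$, possibly zero, and an equivariant isomorphism
$$\cA_D[\mm] \cong \pi_S \otimes \bigotimes_{v \in \Sigma \setminus S} \pibar(\rhobar_v).$$
In particular, for $v \in \Sigma \setminus S$, every irreducible $\GL_n(F_v)$-subrepresentation of $\cA_D[\mm]$ is generic.
\end{thm}

The last assertion passes at once to $\cA_D[\mm^t]$ for all $t$. There is no hypothesis on the size of the residue field at $v$ modulo $\ell$, on any $\rhobar_x$, or on the level, and no further hypothesis on the image of $\rhobar$. Theorem~\ref{thm:var} gives the same conclusion for the middle cohomology of Drinfeld modular varieties, and of the varieties of Laumon, Rapoport and Stuhler~\cite{LRS} attached to balanced algebras. We do not treat algebras that are not balanced, or primes $\ell$ dividing $2n$.

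Sections 2 to 4 concern the split group. We show that the Emerton--Helm family is maximal Cohen--Macaulay over the local deformation ring. It follows that the cusp forms are cut out of a tensor product of local families by a regular sequence. Hellmann~\cite{He} conjectured such a Cohen--Macaulay property, in characteristic zero and at Iwahori level, on the evidence of patching. Our proof combines patching with the Fourier expansion; compare Bao~\cite{Bao}, who uses $q$-expansions in this way for crystalline deformation rings.

Sections 5 and 6 pass to division algebras. Moduli of $\mathcal D$-elliptic sheaves are uniformized by the Drinfeld tower at one place, and contain Lubin--Tate spaces at another. From this we show that the forms on $D^{\times}$ are a direct summand of a complex obtained from the forms on $\GL_n$ by local functors at $S$. Affineness of Drinfeld modular varieties places this summand in the top degree of the complex, where it can be computed by Nakayama's lemma.

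\section{Whittaker lattices}

Write $G = \GL_n$, and let $U$ be the group of upper unipotent matrices. Let $E$ be a local field of characteristic $p$, let $\psi: U(E) \rightarrow \OO^{\times}$ be a nondegenerate character, and put $\cW = \cInd_{U(E)}^{G(E)} \psi$. Over $p$-adic fields the families of~\cite{EH} exist by work of Helm and Moss~\cite{HM}. We give a direct construction in characteristic $p$, and prove its admissibility in section 4.

Let $\rbar: \Gamma_E \rightarrow \GL_n(k)$ be continuous. Let $R = R(\rbar)$ be the universal ring for lifts of $\rbar$ whose determinant is the Teichm\"uller lift of $\det \rbar$. It is a reduced, $\OO$-flat complete intersection of dimension $n^2$. (See~\cite{DHKM}; as $\ell \nmid n$, twisting by characters splits off the determinant.)

A prime $\pp$ of $R[1/\ell]$ gives a Weil--Deligne representation over its residue field $\kappa(\pp)$. By the local Langlands correspondence it gives an irreducible representation $\pi_{\pp}$ of $G(E)$ over an algebraic closure of $\kappa(\pp)$. We use the unitary normalization, which commutes with field automorphisms fixing $\sqrt p$. We call $\pp$ generic if $\pi_{\pp}$ is generic. A closed point is generic if and only if $H^2$ of its adjoint representation vanishes (\cite{BLGGT}, Lemma 1.3.2). By the dimension formula this holds if and only if $R$ is regular there.

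If $\pp$ is generic, there is a nonzero map $\cW \rightarrow \pi_{\pp}$, unique up to a scalar. Let $N_{\pp}$ be the kernel of its $R$-linear extension to $R \otimes \cW$. By uniqueness and Galois descent, $((R \otimes \cW)/N_{\pp}) \otimes_R \kappa(\pp)$ is a $\kappa(\pp)$-form of $\pi_{\pp}$.

\begin{lemma} \label{lem:spec}
Let $\pp$ be a generic closed point of $\Spec R[1/\ell]$, and let $\qq \subseteq \pp$ be a minimal prime. Then $\qq$ is generic, $N_{\qq} \subseteq N_{\pp}$, and $\dim \pi_{\qq}^K = \dim \pi_{\pp}^K$ for every compact open subgroup $K$.
\end{lemma}
\begin{proof}
Let $\Omega$ be an algebraic closure of $\kappa(\qq)$. Let $A \subset \Omega$ be a valuation ring dominating $(R/\qq)_{\pp}$, with residue field $\Omega_0$. It contains a copy of $\Qlbar$. The Frobenius-semisimple Weil--Deligne representation at $\qq$ has the form $\bigoplus \sigma_i \otimes \chi_i$, with $\sigma_i$ indecomposable over $\Qlbar$ and $\chi_i$ unramified. The eigenvalues of Frobenius are units of $A$, so the $\chi_i$ take values in $A^{\times}$.

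The reduction $\bigoplus \sigma_i \otimes \overline{\chi}_i$ has the same semisimplified Weil representation as $\pp$. The powers of its monodromy operator have ranks at least as large as those at $\pp$. For a fixed semisimple Weil representation, the generic monodromy operator maximizes all these ranks, and is the only one to do so up to isomorphism. Hence this reduction is the parameter of $\pi_{\pp}$.

Let $\delta_i$ be the essentially square-integrable representation attached to $\sigma_i$. Let $I$ be the normalized parabolic induction of $\bigotimes (\delta_i \otimes \chi_i)$, with coefficients in $A$. Each $I^K$ is finite free over $A$. The segments are unlinked over $\Omega_0$, hence over $\Omega$. Thus $I \otimes \Omega_0 = \pi_{\pp}$ and $I \otimes \Omega = \pi_{\qq}$, and both are generic.

The $\psi^{-1}$-coinvariants of $I^{\vee}$ form a torsion-free $A$-module whose generic and special fibres are one-dimensional. Such a module is free of rank one. There is therefore a map $\cW \rightarrow I$ that is nonzero over $\Omega_0$, and $N_{\qq} \subseteq N_{\pp}$ follows.
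\end{proof}

Every component of $\Spec R[1/\ell]$ has a regular closed point, so all minimal primes are generic. We define
$$\cV(\rbar) = (R \otimes \cW) \Big/ \bigcap_{\qq \text{ minimal}} N_{\qq}.$$
This is a torsion-free $R$-module, and its formation commutes with enlarging $\OO$. Let $\pibar(\rbar)$ be the smooth dual of $\cV(\rbar^{\vee}) \otimes_{R(\rbar^{\vee})} k$. It is a subrepresentation of $\Ind_{U(E)}^{G(E)} \psi^{-1}$.

In the global setting put $G_x = G(F_x)$, $R_x = R(\rhobar_x)$ and $\cV_x = \cV(\rhobar_x)$. Put also
$$G_{\Sigma} = \prod_{x \in \Sigma} G_x, \qquad R_{\Sigma} = \widehat{\bigotimes}_{x \in \Sigma} R_x, \qquad \cV_{\Sigma} = R_{\Sigma} \otimes_{\otimes R_x} \bigotimes_{x \in \Sigma} \cV_x.$$
The ring $R_{\Sigma}$ is Cohen--Macaulay of dimension $1 + (n^2-1)|\Sigma|$. A finitely generated $R_x$-submodule $N_x$ of $\cV_x$ embeds in a free module, and completed tensor product with an $\OO$-flat module is exact. So $\cV_{\Sigma}$ is the filtered union of the modules $\widehat{\bigotimes} N_x$, each of which embeds in a free $R_{\Sigma}$-module.

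\section{Cusp forms on $\GL_n$}

Let $\omega$ be the Teichm\"uller lift of $\det \rhobar$, regarded also as an idele class character. Fix a place $u \notin \Sigma$, and an element $a \in F_u^{\times}$ of nonzero valuation with $\omega(a) = 1$. Unless we say otherwise, a level is a group $K = K^{\Sigma}\prod_{x \in \Sigma} K_x$ with every $K_x$ open and pro-$p$.

Let $\cC^K$ be the module of finitely supported $\OO$-valued functions on $G(F) \backslash G(\AA)/Ka^{\ZZ}$, and let $\cA^K$ be the space of all $k$-valued functions on this set. Put $\cA = \varinjlim \cA^K$. The stabilizers in $G(F)$ are finite $p$-groups, so integration identifies $\cA^K$ with $\Hom(\cC^K,k)$. This duality exchanges $\mm$ and $\mm^{\vee}$.

\begin{lemma} \label{lem:cusp}
The module $\cC^K_{\mm}$ is the localization of the cusp forms, and is finite free over $\OO$. The space $\cA^K_{\mm}$ is a direct summand of $\cA^K$, and equals $\cC^K_{\mm} \otimes k$.
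\end{lemma}
\begin{proof}
By Xue~\cite{Xue}, compactly supported automorphic functions of fixed level on a split reductive group, with values in $\OO$, form a finitely generated module over the spherical Hecke algebra at $u$. (This is stated modulo a central lattice. Take the lattice at $u$ and use the grading by degree to remove it.)

The constant terms along a proper parabolic subgroup, with Levi factor $L$, lie in finitely many spaces of $\OO$-valued functions on $L(F) \backslash L(\AA)$ of fixed level. By Xue's theorem and duality, the Hecke algebra $\TT_L$ acting on such a space is $\OO$-flat, of finite type, and finite over $\TT$.

Suppose that $\TT_L$ has a maximal ideal over $\mm$. By flatness it lifts to a $\overline{\ZZ}_{\ell}$-point. This point is the system of eigenvalues of an automorphic form on $L$, hence of a representation induced from a cuspidal one. L.~Lafforgue's correspondence~\cite{La} attaches to it a reducible Galois representation whose reduction has the characteristic polynomials of $\rhobar$. This is impossible. So the constant terms vanish after localization at $\mm$. The cusp forms are finite over $\OO$ by Harder's theorem, and the first claim follows.

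Thus $\mm$ is isolated in the support of the finitely generated module $\cC^K \otimes k$, if it lies there at all, and $\cC^K_{\mm} \otimes k$ is a direct summand. Dually, $\cA^K_{\mm^{\vee}}$ is a direct summand of $\cA^K$ of the same dimension. The same holds with $\mm$ and $\mm^{\vee}$ exchanged. Counting dimensions, the inclusions $\cC^K_{\mm} \otimes k \subseteq \cA^K_{\mm}$ and $\cC^K_{\mm^{\vee}} \otimes k \subseteq \cA^K_{\mm^{\vee}}$ are both equalities.
\end{proof}

Let $Z$ be the $\ell$-part of the finite group $F^{\times} \backslash \AA^{\times}/a^{\ZZ}(K \cap \AA^{\times})$. It is independent of $K$ and acts through $\TT$. Taking determinants and using $\ell \nmid pn$, one sees that it acts freely on $G(F) \backslash G(\AA)/Ka^{\ZZ}$. Hence the coinvariants
$$M^K = (\cC^K_{\mm})_Z$$
are free over $\OO$. Put $M = \varinjlim M^K$.

Let $\RR$ be the universal ring for deformations of $\rhobar$ that have determinant $\omega$ and are unramified outside $\Sigma$. A choice of universal lift makes it an $R_{\Sigma}$-algebra.

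\begin{lemma} \label{lem:pres}
The ring $\RR$ is reduced, finite flat over $\OO$, and a quotient of $\TT$. There is a power series ring $\Lambda$ over $R_{\Sigma}$, and a system of parameters $\unif, f_1, \dots, f_s$ of $\Lambda$, such that $\RR = \Lambda/(f_1,\dots,f_s)$. Every component of $\Spec R_{\Sigma}$ contains the image of a point of $\Spec \RR[1/\ell]$.
\end{lemma}
\begin{proof}
For geometrically absolutely irreducible $\rhobar$ and $\ell \nmid n$, de Jong (\cite{dJ}, Theorem 3.5) deduces that $\RR$ is finite flat over $\OO$ from his conjecture. Gaitsgory~\cite{Ga} proves that conjecture for odd $\ell$.

Adding frames at $\Sigma$ adds $j = n^2|\Sigma| - 1$ variables to $\RR$. We have $H^0(\Gamma_F, \ad^0 \rhobar(1)) = 0$. The usual Poitou--Tate calculation (see~\cite{CHT}, section 2.2) then presents the framed ring over $R_{\Sigma}$ with $g$ generators and at most $g - |\Sigma| + 1$ relations. Killing the frame variables presents $\RR$ with at most $\dim \Lambda - 1$ relations. As $\RR/\unif$ is Artinian, these relations and $\unif$ form a system of parameters. Each component of $\Spec \Lambda$ therefore meets $\Spec \RR$ in dimension one, which gives the last claim.

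A characteristic zero point $\rho$ of $\RR$ has $\ad^0 \rho$ pure of weight zero by~\cite{La}. Its tangent space is the space of Frobenius invariants in the geometric $H^1$ of $\ad^0 \rho$ on the open curve. That $H^1$ has weights at least one by Deligne, so the tangent space vanishes, and $\RR$ is reduced. Finally $\RR$ is generated by traces of Frobenius elements, by the theorems of Carayol and Chebotarev.
\end{proof}

By~\cite{La} and multiplicity one,
$$M \otimes \Qlbar = \bigoplus_{z: \RR \rightarrow \Qlbar} \Pi_z, \qquad \Pi_z = \bigotimes_{x \in \Sigma} \pi_{z_x},$$
where $z_x$ is the point of $R_x$ below $z$. Each $z_x$ is generic, so $R_{\Sigma}$ is regular at $z$. The action of $\TT$ makes $M$ an $\RR$-module.

\begin{prop} \label{prop:fourier}
There is an equivariant surjection $\lambda: \RR \otimes_{R_{\Sigma}} \cV_{\Sigma} \rightarrow M$. The Whittaker coinvariants of the $G_{\Sigma}$-representation $\cA[\mm^{\vee}]$ have dimension at most one.
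\end{prop}
\begin{proof}
Take the local characters $\psi_x$ to come from a character $\psi$ of $U(F) \backslash U(\AA)$. Choose a diagonal $d \in G(\AA^{\Sigma})$ such that the conjugate of $\psi$ by $d$ has conductor zero outside $\Sigma$. Let $\varphi^{\Sigma}$ be the spherical Whittaker function supported on $U(\AA^{\Sigma})dK^{\Sigma}$ with value $1$ at $d$. For $\varphi \in \bigotimes_{x \in \Sigma} \cW_x$, the Poincar\'e series
$$g \mapsto \sum_{i \in \ZZ}\ \sum_{\gamma \in U(F) \backslash G(F)} (\varphi \otimes \varphi^{\Sigma})(\gamma a^i g)$$
has compact support modulo $G(F)a^{\ZZ}$. Let $\lambda(\varphi)$ be its image in $M$, and extend $\RR$-linearly. The composite of $\lambda$ with $M \rightarrow \Pi_z$ is a multiple of the tensor product of the maps $\cW_x \rightarrow \pi_{z_x}$. As $M$ is $\OO$-flat, Lemma~\ref{lem:spec} shows that $\lambda$ factors through $\RR \otimes \cV_{\Sigma}$.

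The smooth dual of $M/\mm M$ is $\cA[\mm^{\vee}]$. Let $f$ lie in this space, and let $W_f$ be its $\psi^{-1}$-Whittaker function. Let $P$ be the mirabolic subgroup. By Lemma~\ref{lem:cusp} the form $f$ is cuspidal, so
$$f(g) = \sum_{\gamma \in U(F) \backslash P(F)} W_f(\gamma g).$$
This expansion is valid over $k$, because its proof uses only Fourier analysis on pro-$p$ groups.

Suppose that $W_f$ vanishes on $P_{\Sigma}d$. The Hecke recursion determines a spherical Whittaker eigenfunction from its value at $d$, so $W_f$ vanishes on $P_{\Sigma} \times G(\AA^{\Sigma})$. Then so does $f$, and $f = 0$ by weak approximation. Thus $\cA[\mm^{\vee}]$ embeds in $\Ind_{U_{\Sigma}}^{P_{\Sigma}} \psi^{-1}$. The latter has one-dimensional Whittaker coinvariants (\cite{Vi}, III.1), which gives the second claim.

By unfolding, the pairing of $f$ with $\lambda(\varphi)$ is a unit times $\int_{U_{\Sigma} \backslash G_{\Sigma}} \varphi(g) W_f(gd)\,dg$. If this vanishes for all $\varphi$, then $f = 0$ by the previous paragraph. So $\lambda$ is surjective by Nakayama's lemma.
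\end{proof}

\section{The Cohen--Macaulay property}

\begin{thm} \label{thm:CM}
For every $E$ and $\rbar$, and every open pro-$p$ subgroup $K$ of $G(E)$, the $R(\rbar)$-module $\cV(\rbar)^K$ is finitely generated, and is maximal Cohen--Macaulay or zero.
\end{thm}
\begin{proof}
We may enlarge $k$. By Moret-Bailly~\cite{MB}, a continuous homomorphism from $\Gamma_E$ to a finite group is the restriction, at a place with completion $E$, of a surjection from the Galois group of some global function field. So for this proof we may assume that $\rbar$ is one of the $\rhobar_x$ with $x \in \Sigma$, and that $\rhobar$ has image $\GL_n(k)$. Its geometric image then contains $\SL_n(k)$. Extend the given subgroup to a level, again called $K$, with $\cV_x^{K_x} \neq 0$ at the other places of $\Sigma$.

We first recall the Taylor--Wiles construction; see~\cite{CHT}, and~\cite{BHKT} for function fields. For large $k$ the $\SL_n(k)$-module $\ad^0$ is irreducible and has vanishing $H^1$. Put $h = \dim H^1(\Gamma_{F,\Sigma}, \ad^0 \rhobar(1))$. For each $N \geq 1$, Chebotarev's theorem gives a set $Q_N$ of $h$ places, disjoint from $\Sigma \cup \{u\}$, that kills this group and has the following properties. For $w \in Q_N$ the residue field $k_w$ has order $1$ modulo $\ell^N$, and $\rhobar(\mathrm{Frob}_w)$ has $n$ distinct eigenvalues in $k$. Let $\RR_N$ be the deformation ring for $\Sigma \cup Q_N$. After adding frames at $\Sigma$, it is a quotient of
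$$R_{\infty} = R_{\Sigma}[[X_1,\dots,X_{|\Sigma| - 1 + (n-1)h}]].$$

Let $\Delta_N$ be the $\ell$-part of $\prod_{w \in Q_N} (k_w^{\times})^n/k_w^{\times}$. Let $K_N$ be obtained from $K$ by imposing at $Q_N$ the kernel of the map from the Iwahori subgroup to $\Delta_N$. An ordering of the Frobenius eigenvalues at each $w$ gives an idempotent $e$ in the algebra of $U_w$-operators. Put $M_N = e(\cC^{K_N}_{\mm})_Z$, where now $\mm$ omits the places of $Q_N$.

The stabilizers in $\PGL_n(F)$ are finite $p$-groups, so $Z \times \Delta_N$ acts freely on the double coset space. By Lemma~\ref{lem:cusp}, whose proof applies at level $K_N$, the module $M_N$ is finite free over $\OO[\Delta_N]$. Every lift of $\rhobar_w$ is a sum of characters, so local-global compatibility shows that $\Delta_N$ acts through $\RR_N$.

Over $k$ the Iwahori--Hecke algebra at $w$ is $k[\ZZ^n \rtimes S_n]$. The trace to hyperspecial level is $\sum_{\sigma \in S_n} \sigma$, and $S_n$ permutes the $n!$ generalized eigenspaces of $\ZZ^n$ simply transitively. So the trace followed by $e$ is the identity on $M_N^{\Delta_N}/\unif$. Comparing ranks, $e: M^K \rightarrow M_N^{\Delta_N}$ is an isomorphism. Together with the norm of $\Delta_N$, it identifies $(M_N)_{\Delta_N}$ with $M^K$.

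We next lift $\lambda$. The stabilizers of $G(\OO_{F_w})$ on $U(F_w) \backslash G(F_w)$ are pro-$p$, so $\cW_w$ is projective over $G(\OO_{F_w})$. The component of $\varphi^{\Sigma}$ at $Q_N$ is therefore the $\Delta_N$-norm of a vector of level $K_N$. Form Poincar\'e series with this vector and apply $e$. As in Proposition~\ref{prop:fourier}, we obtain a map
$$\lambda_N: \RR_N \otimes_{R_{\Sigma}} \cV_{\Sigma}^K \rightarrow M_N,$$
whose composite with $M_N \rightarrow M^K$ is $\lambda$.

Add frames and patch along an ultrafilter, as in~\cite{Sch}. We obtain an $R_{\infty}$-module $M_{\infty}$ that is finite free over a power series ring over $\OO$ in $n^2|\Sigma| - 1 + (n-1)h$ variables. This ring acts through the image of $R_{\infty}$, and the quotient of $M_{\infty}$ by its variables is $M^K$. It has the same dimension as $R_{\infty}$, so $M_{\infty}$ is maximal Cohen--Macaulay or zero. The $\lambda_N$ patch to a map
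$$\lambda_{\infty}: R_{\infty} \otimes_{R_{\Sigma}} \cV_{\Sigma}^K \rightarrow M_{\infty}.$$
It lifts $\lambda$, so it is surjective by Nakayama's lemma.

We claim that $\lambda_{\infty}$ is injective. Its source is a union of submodules of free modules, so it suffices to check this at each minimal prime $\qq$ of $R_{\infty}$. By Lemma~\ref{lem:pres}, some point $z$ of $\RR[1/\ell]$ lies on the component of $\qq$. The ring $R_{\infty}$ is regular at $z$. By the Auslander--Buchsbaum formula $M_{\infty}$ is free at $z$, and its rank is at least $\dim \Pi_z^K$. By Lemma~\ref{lem:spec} the source has rank exactly $\dim \Pi_z^K$ at $\qq$. This proves the claim.

By faithful flatness, $\cV_{\Sigma}^K$ is finitely generated over $R_{\Sigma}$. We may assume that it is nonzero, and then it is maximal Cohen--Macaulay. Write it as $\widehat{\bigotimes} N_x$ with $N_x \subseteq \cV_x^{K_x}$ finitely generated. Enlarging any $N_x$ would enlarge the tensor product, so $N_x = \cV_x^{K_x}$. Modulo $\unif$, depth and dimension are additive in completed tensor products over $k$. Hence each factor is maximal Cohen--Macaulay.
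\end{proof}

We return to the representation $\rhobar$ of the introduction, and to the notation of Lemma~\ref{lem:pres}.

\begin{cor} \label{cor:split}
The sequence $\unif, f_1, \dots, f_s$ is regular on $\Lambda \otimes_{R_{\Sigma}} \cV_{\Sigma}^K$ whenever this module is nonzero, and $\lambda$ is an isomorphism. For every subset $V$ of $\Sigma$, the representation $\bigotimes_{v \in V} (\cV_v \otimes_{R_v} k)$ is admissible and its endomorphisms are scalars.
\end{cor}
\begin{proof}
A system of parameters is regular on a maximal Cohen--Macaulay module. In particular $\RR \otimes \cV_{\Sigma}^K$ is $\OO$-flat. At a point $z$ of $\RR[1/\ell]$ the module $\cV_{\Sigma}^K$ is free, of rank $\dim \Pi_z^K$. So the surjection $\lambda$ is an isomorphism.

It follows that $\cA[\mm^{\vee}] = \bigotimes_{x \in \Sigma} \pibar(\rhobar_x^{\vee})$. Each factor is a nonzero space of Whittaker functions, so it has nonzero Whittaker coinvariants. By Proposition~\ref{prop:fourier} these are one-dimensional. Consider an endomorphism of $\bigotimes_{v \in V} \pibar(\rhobar_v^{\vee})$ that kills the coinvariants. Its image is a space of Whittaker functions with zero coinvariants, so it is zero. Thus all endomorphisms are scalars, and we conclude by duality.
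\end{proof}

\section{The Lubin--Tate tower}

In this section $G$ denotes $\GL_n(E)$. Let $C$ be the completion of an algebraic closure of $E$. We use vector bundles on the Fargues--Fontaine curve of $E$, with the conventions of~\cite{FS}; here $\mathcal E_0$ is the trivial bundle of rank $n$ and $\mathcal E_1$ is the stable bundle of slope $1/n$. Let $B$ be the division algebra of endomorphisms of $\mathcal E_1$.

Let $\cT$ be the space of injections $\mathcal E_0 \rightarrow \mathcal E_1$ whose cokernel has length one at the point given by $C$. It is the Lubin--Tate space at infinite level, and also the Drinfeld space at infinite level. The group $G \times B^{\times}$ acts on it, and $\cT/B^{\times}$ is Drinfeld's space $\Omega \subset \mathbb P^{n-1}$. We call a {\em tower} either $\cT$, or $\cT$ with $G$ acting through $g \mapsto {}^tg^{-1}$. We identify $B^{\times}$ with $(B^{\mathrm{op}})^{\times}$ by inversion when needed. The results below hold for both towers by transport of structure.

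Let $H$ be an auxiliary locally pro-$p$ group. Write $\mathbf D(-)$ for the derived category of smooth representations over $k$. It is the category of \'etale complexes on the classifying stack over $C$ (\cite{FS}, Theorem V.1.1). For a space $X$ over $C$ with a group action, $R\Gamma(X)$ denotes the direct image of $k$ on the classifying stack. Define
$$\Phi: \mathbf D(G \times H) \rightarrow \mathbf D(B^{\times} \times H), \qquad \Phi(\pi) = R\Gamma([\cT/G], \pi)[n-1].$$
This is the analogue for $\ell \neq p$ of the functor of~\cite{Sch}. For $J \subset B^{\times}$ open and pro-$p$, put $\Phi^J(\pi) = \Phi(\pi)^J$.

\begin{prop} \label{prop:retract}
\begin{enumerate}
\item There is a bounded complex $\cP_J$ of finitely generated projective smooth $k[G]$-modules such that $\Phi^J = \Hom_G(\cP_J,-)$.
\item Let $\cY$ be a profinite set with a continuous action of $B^{\times} \times H$. Suppose that $Y = (\cT \times \cY)/B^{\times}$ is, equivariantly for $G \times H$, an open subspace of $X$, where $X$ is the limit of a finite \'etale tower of analytified separated varieties over $C$. Then $C^{\infty}(\cY,k)$ is naturally a retract of $\Phi(R\Gamma(X)[n-1])$.
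\end{enumerate}
\end{prop}
\begin{proof}
Let $i: [*/G] \rightarrow \Bun_n$ and $j: [*/B^{\times}] \rightarrow \Bun_n$ be the open strata of $\mathcal E_0$ and $\mathcal E_1$. We work over $C$, and multiply all stacks by $[*/H]$. Let $T$ and $T'$ be the Hecke operators of the standard representation and its dual. The stalk of $TA$ at $\mathcal E$ is the cohomology of $A$ on the space of bundles containing $\mathcal E$ with colength one, shifted by $n-1$. For $T'$ one uses the bundles contained in $\mathcal E$.

By~\cite{FS}, section IX.2, the Hecke action is monoidal and preserves compact objects. In particular $T$ is left adjoint to $T'$. Since $\ell \nmid n$, the trivial representation is a direct summand of $\mathrm{std}^{\vee} \otimes \mathrm{std}$. Hence {\em the identity functor is a direct summand of $T'T$}.

A subsheaf of $\mathcal E_1$ of colength one has degree zero and no subbundle of positive slope, so it is trivial. Therefore
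\begin{equation} \label{eq:phi}
j^*T' = \Phi \circ i^*.
\end{equation}
By adjunction, $\Phi^J$ is represented by $i^*Tj_! \cInd_J^{B^{\times}} k$. This is a compact object of $\mathbf D(G)$ (\cite{FS}, Theorem V.4.1), which proves (1).

For (2), put $\sigma = C^{\infty}(\cY,k)$, and let $\alpha: j_!\sigma \rightarrow j_*\sigma$ be the canonical map. We have $i^*TA = R\Gamma(\mathbb P^{n-1}, h^*A)[n-1]$, where $h: [\mathbb P^{n-1}/G] \rightarrow \Bun_n$ is cohomologically smooth. The preimage under $h$ of the stratum of $\mathcal E_1$ is $[\Omega/G]$. On $\Omega$, the pullback of $\sigma$ is the direct image of $k$ along the proper map $Y \rightarrow \Omega$. By smooth base change, $i^*T(\alpha)$ is thus the shift by $n-1$ of the canonical map $R\Gamma_c(Y) \rightarrow R\Gamma(Y)$.

As $Y$ is open in the partially proper space $X$, this map factors through $R\Gamma(X)$. Apply $\Phi$ and use~(\ref{eq:phi}). We find that $j^*T'T(\alpha)$ factors through $\Phi(R\Gamma(X)[n-1])$. But $j^*(\alpha) = \mathrm{id}_{\sigma}$ is a direct summand of $j^*T'T(\alpha)$. This proves (2).
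\end{proof}

Equation~(\ref{eq:phi}) is special to the slopes $\pm 1/n$ modulo $\ZZ$. It is the source of our restriction on the local invariants.

\section{$\mathcal D$-elliptic sheaves}

Let $D'$ be $M_n(F)$ or a central division algebra of degree $n$, and let $\infty$ be a place where it splits. Let $B_{\infty}$ be the division algebra over $F_{\infty}$ of invariant $-1/n$. For small compact open $K \subset B_{\infty}^{\times} \times D'^{\times}(\AA^{\infty})$, let $X_K = X_K(D',\infty)$ be the geometric generic fibre of the moduli space of $\mathcal D'$-elliptic sheaves with pole $\infty$ and level $K$, divided by $a^{\ZZ}$. Level structures at $\infty$ are those of~\cite{Dr} and~\cite{LRS}, section 8. We use the following known facts. The isomorphisms in them are compatible with the group actions as $K$ varies.

\begin{enumerate}
\item[(a)] The scheme $X_K$ is smooth of dimension $n-1$. It is affine if $D' = M_n(F)$~\cite{Dr}, and projective if $D'$ is a division algebra~\cite{LRS}.
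\item[(b)] Let $K = J_{\infty}K^{\infty}$. The analytification of $X_K$ at $\infty$ is
$$D'^{\times} \backslash \big(\cT_{\infty}/J_{\infty} \times D'^{\times}(\AA^{\infty})/K^{\infty}a^{\ZZ}\big),$$
where $\cT_{\infty}$ is a tower for $F_{\infty}$~\cite{Dr,BS,HX}. In the language of~\cite{HX}, a level structure at $\infty$ trivializes the Tate module of the local shtuka at $\infty$, so the coverings that occur are Drinfeld's.
\item[(c)] Let $x \neq \infty$ be another split place of $D'$. Let $D$ have invariant $-1/n$ at $\infty$, invariant $1/n$ at $x$, and the invariants of $D'$ elsewhere. In the analytification of $X_K$ at $x$, the open subspace of points with supersingular reduction is
$$D^{\times} \backslash \big(\cT_x/K_x \times D^{\times}(\AA^x)/K^xa^{\ZZ}\big),$$
where $\cT_x$ is a tower for $F_x$. This follows from the description of the supersingular points in~\cite{LRS}, sections 9 and 10, and the Serre--Tate theorem~\cite{Bo1}; see also~\cite{AH}.
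\end{enumerate}
Some of these sources take $\infty$ of degree one for convenience. For places of arbitrary degree see~\cite{Dr,BS,Sp,AH}.

From now on all automorphic functions are invariant under $a^{\ZZ}$. This loses nothing in Theorem~\ref{thm:main}, since the centre acts on $\cA_D[\mm]$ through $\omega$. At each place $y \in \Sigma$ where a tower is used we fix an open pro-$p$ subgroup $J_y$. We write $\Phi_y = \Hom_{G_y}(\cP_y,-)$ for the functor of Proposition~\ref{prop:retract}(1), and $\Phi_{S'}$ for the composite of these functors over $y \in S'$.

Suppose that $\infty$ and the ramified places of $D'$ lie in $\Sigma$. Let $X$ be the limit of the $X_K$, with level $J_y$ at these places and shrinking level at the other places of $\Sigma$. Let $\cA_{D'}^J$ denote the functions of level $J_y$ at the ramified places. By (b), smooth base change, and the comparison of algebraic and analytic \'etale cohomology, we have an equivariant isomorphism
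\begin{equation} \label{eq:unif}
R\Gamma(X)[n-1] \cong \Phi_{\infty}(\cA_{D'}^J).
\end{equation}

\begin{lemma} \label{lem:amp}
For $y \in \Sigma$ and either tower, $\Phi_y(\cV_y/\unif)$ has no cohomology in positive degrees.
\end{lemma}
\begin{proof}
The statement is local, so we may enlarge $\Sigma$ to have at least two elements. Take small $K_x$ for $x \neq y$, and let $K^y$ be the resulting level away from $y$. Apply~(\ref{eq:unif}) with $D' = M_n(F)$ and $\infty = y$. By (a) and Artin vanishing, $\Phi_y(\cA^{K^y})$ has cohomology in degrees at most zero. The automorphism $g \mapsto {}^tg^{-1}$ of $\cA$ gives the same for the other tower.

Localizing at $\mm$ gives a bounded complex of free $k[Z]$-modules. Its $Z$-coinvariants are $\Phi_y(M^{K^y}/\unif)$, by Lemma~\ref{lem:cusp}, so this complex also has cohomology in degrees at most zero. By Corollary~\ref{cor:split} it is quasi-isomorphic to the Koszul complex of $f_1,\dots,f_s$ on
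$$\Lambda \otimes_{R_{\Sigma}} \Big(\Phi_y(\cV_y/\unif)\ \widehat{\otimes}_k\ \widehat{\bigotimes}_{x \neq y} \cV_x^{K_x}/\unif\Big).$$
By Nakayama's lemma, that Koszul complex has the same top nonzero cohomological degree as $\Phi_y(\cV_y/\unif)$.
\end{proof}

\begin{prop} \label{prop:top}
Let $\Sigma = S' \sqcup V$. The complex $\Phi_{S'}(\cA)_{\mm}$ has no cohomology in positive degrees. If $N$ is a direct summand of its $H^0$, as a $\TT[G_V]$-module, then $N/\mm N$ is a finite direct sum of copies of $\bigotimes_{v \in V} (\cV_v \otimes_{R_v} k)$.
\end{prop}
\begin{proof}
At each level this is a bounded complex of finite free $k[Z]$-modules, with $Z$-coinvariants $\Phi_{S'}(M/\unif)$. By Corollary~\ref{cor:split} the latter is a Koszul complex as above, built from the $\Phi_y(\cV_y/\unif)$ for $y \in S'$ and the $\cV_v/\unif$ for $v \in V$. Lemma~\ref{lem:amp} and Nakayama's lemma give the first claim.

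Top cohomology commutes with tensor products, and $\mm$ generates the maximal ideal of $\RR$. Hence
$$H^0(\Phi_{S'}(\cA))/\mm \cong \bigotimes_{y \in S'} \big(H^0(\Phi_y(\cV_y/\unif)) \otimes_{R_y} k\big) \otimes \bigotimes_{v \in V} (\cV_v \otimes_{R_v} k).$$
The first factor is finite-dimensional. The second has only scalar endomorphisms, by Corollary~\ref{cor:split}. So every direct summand is a sum of copies of the second factor.
\end{proof}

\begin{prop} \label{prop:summand}
Let $D$ be balanced, and ramified at $S$. For suitable towers, $\cA_D^J$ is a retract of $\Phi_S(\cA)$ in $\mathbf D(G_{\Sigma \setminus S})$, compatibly with the Hecke operators.
\end{prop}
\begin{proof}
We use induction on $|S|$. There is nothing to prove if $S$ is empty. Otherwise choose $\infty$ and $x$ in $S$, with invariants $-1/n$ and $1/n$. Let $D'$ be the balanced algebra obtained by making these two invariants zero, and let $X$ be as in~(\ref{eq:unif}).

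Let $\cY$ be the quotient of $D^{\times} \backslash D_{\AA}^{\times}$ by $a^{\ZZ}$, by $K^{\Sigma}$, and by the $J_y$ for $y \in S \setminus \{x\}$. It is profinite because $D$ is a division algebra. By (c), Proposition~\ref{prop:retract}(2) applies at $x$, with $H = G_{\Sigma \setminus S}$. Take $J_x$-invariants. The cohomology of $X$ does not depend on the algebraically closed base field, so~(\ref{eq:unif}) shows that $\cA_D^J$ is a retract of $\Phi_x\Phi_{\infty}(\cA_{D'}^J)$.

All the maps commute with the Hecke operators at $w \notin \Sigma$, as one sees by adding $G_w$ to $H$ and taking invariants. The inductive hypothesis for $D'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $V = \Sigma \setminus S$ and $\pibar_V = \bigotimes_{v \in V} \pibar(\rhobar_v)$. Apply Propositions~\ref{prop:top} and~\ref{prop:summand} to $\rhobar^{\vee}$. They show that $\cA_D^J/\mm^{\vee}$ is a finite direct sum of copies of the smooth dual of $\pibar_V$. Integration identifies the smooth dual of $\cA_D^J/\mm^{\vee}$ with $\cA_D^J[\mm]$. So the latter is a finite direct sum of copies of $\pibar_V$.

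As $\pibar_V$ has only scalar endomorphisms, the evaluation map
$$\Hom_{G_V}(\pibar_V, \cA_D^J[\mm]) \otimes \pibar_V \rightarrow \cA_D^J[\mm]$$
is an isomorphism. Take for $\pi_S$ the direct limit of these multiplicity spaces over $J$. Finally, an irreducible $G_v$-subrepresentation of $\cA_D[\mm]$ embeds in $\pibar(\rhobar_v)$, and is therefore generic.
\end{proof}

\begin{thm} \label{thm:var}
Let $D$ be balanced, possibly $M_n(F)$. Let $\infty \in \Sigma \setminus S$, and put $X_K = X_K(D,\infty)$, where $K = K_{\Sigma}K^{\Sigma}$ with $K_{\Sigma}$ a small pro-$p$ product of local subgroups. Then $H^i_c(X_K,k)_{\mm} = 0$ for $i < n-1$. If $D$ is a division algebra, the same holds for all $i \neq n-1$. Moreover
$$\varinjlim_{K_{\Sigma}} H^{n-1}_c(X_K,k)[\mm] \cong \pi' \otimes \bigotimes_{v \in \Sigma \setminus (S \cup \{\infty\})} \pibar(\rhobar_v)$$
for an admissible representation $\pi'$ of $B_{\infty}^{\times} \times \prod_{x \in S} D_x^{\times}$. In particular, for each such $v$, every irreducible $\GL_n(F_v)$-subrepresentation of this space is generic.
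\end{thm}
\begin{proof}
By~(\ref{eq:unif}) and Proposition~\ref{prop:summand}, the complex $R\Gamma(X)[n-1]$ is a retract of $\Phi_{S \cup \{\infty\}}(\cA)$. Apply Proposition~\ref{prop:top} to $\rhobar^{\vee}$. It shows that $H^i(X_K,k)_{\mm^{\vee}} = 0$ for $i > n-1$, and it describes $H^{n-1}/\mm^{\vee}$. Poincar\'e duality gives the vanishing for $i < n-1$, and the factorization follows as in the previous proof. If $D$ is a division algebra then $H^i_c = H^i$ by (a). The same argument for $\rhobar$ then gives the vanishing for $i > n-1$.
\end{proof}

\end{document}
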